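\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\vp}{\varphi}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Solitary waves on columnar vortices]
{Existence of solitary waves on columnar vortices in an unbounded ideal fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct axisymmetric solitary wave solutions of the Euler equations in $\R^3$ that travel along a columnar vortex with monotone vorticity, such as the Rankine or the Lamb--Oseen vortex. Waves that widen the core exist exactly for $c_0<c<c_*$, where $c_0$ is the speed of long Kelvin waves and $c_*^2/2$ is the pressure deficit on the axis. There are waves of arbitrarily small energy. Near $c_*$ the waves carry an arbitrarily large stagnant bubble (vortex breakdown).
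\end{abstract}

\maketitle

\section{Introduction}

We study solitary waves travelling along a straight vortex in an ideal fluid that fills the whole space. The motion obeys the Euler equations
\begin{equation}\label{euler}
\partial_t\bu+(\bu\cdot\nabla)\bu+\nabla\Pi=0,\qquad \dv\bu=0\qquad\text{in }\R^3,
\end{equation}
and in cylindrical coordinates the undisturbed state is the {\it columnar vortex} $\bu_0=v(r)e_\theta$, $v\geq0$. Small axisymmetric bulges propagate along its core \cite{Ke}, and waves of finite amplitude underlie Benjamin's theory of vortex breakdown \cite{B1,B2}.

In a pipe, long waves formally obey the Korteweg--de Vries equation. In an unbounded fluid the outer flow makes the dispersion nonlocal, as a deep layer does for internal waves, and the phase speed behaves like $c_0-Ck^2\log(1/|k|)$. Solitary waves in this setting go back to the formal theories of Leibovich \cite{Le} and Pritchard \cite{Pr} in 1970, and were computed for a model equation in \cite{LR}. We ask whether \eqref{euler} itself has such solutions, and at which speeds.

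Set $y=r^2/2$. We regard the circulation $K=rv$ and the Rayleigh discriminant $\Phi=r^{-3}\partial_r(K^2)$ as functions of $y$, so that $K(y)^2=2\int_0^ys\Phi(s)\,ds$. Our standing assumption is
\begin{equation}\label{H}
\Phi\geq0\ \text{is bounded and nonincreasing},\qquad 0<\int_0^\infty\Phi(y)\,dy<\infty .
\end{equation}
We take $\Phi$ right-continuous. If $\omega$ is the vorticity, then $\Phi=2\omega v/r$. Hence \eqref{H} holds whenever $\omega\geq0$ is bounded and nonincreasing, with finite nonzero total circulation.

We look for solutions of the form
\begin{equation}\label{ansatz}
\bu=-\frac{cr}{2}\vp_z\,e_r+\frac{K(Y)}{r}\,e_\theta+c\Big(\vp+\frac r2\vp_r\Big)e_z,\qquad Y=(1-\vp)y,
\end{equation}
where $c>0$ and $\vp\leq1$ is evaluated at $(r,z-ct)$. In the frame of the wave the stream function is $-cY$. Each stream surface keeps the circulation and the Bernoulli head that it has in the undisturbed vortex. On the {\it bubble} $\{\vp=1\}$, which may be empty, the fluid is at rest in that frame.

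As in the theory of vortex rings \cite{Ni}, we view $\vp$ as a function of $x=(x',z)\in\R^4\times\R$, with $r=|x'|$. Then \eqref{ansatz} solves \eqref{euler} as soon as (see Appendix A)
\begin{equation}\label{eq}
-\Delta\vp=\mu f(y,\vp)\quad\text{in }\R^5,\qquad \mu=\frac1{c^2},\qquad
f(y,t)=\begin{cases}t\,\Phi((1-t)y),&t<1,\\ 0,&t\geq1.\end{cases}
\end{equation}
This is the Bragg--Hawthorne equation, with the stagnant bubble of \cite{KEE,WR}.

A {\it solitary wave} of speed $c$ is a nonzero function $\vp(r,z)\leq1$ that belongs to $W^{2,p}_{\rm loc}(\R^5)$ for all $p<\infty$, solves \eqref{eq} almost everywhere and tends to zero at infinity. Its {\it amplitude} is $M=\sup\vp$. A positive wave pushes all the stream surfaces outward. We call a function {\it monotone} if it is nonnegative, even in $z$, and nonincreasing in $r$ and in $|z|$.

Two speeds govern the problem:
\begin{equation}\label{speeds}
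c_0^2=\sup_{\phi\neq0}\frac{\int_{\R^4}\Phi\phi^2\,dx'}{\int_{\R^4}|\nabla\phi|^2\,dx'},
\qquad
c_*^2=\int_0^\infty\Phi(y)\,dy=2\int_0^\infty\frac{v(r)^2}{r}\,dr,
\end{equation}
where $\phi\in\dot H^1(\R^4)$ is radial. The first is the speed of the fastest long linear wave. The square of the second is twice the pressure difference between infinity and the axis. We write $\mu_0=c_0^{-2}$ and $\mu_*=c_*^{-2}$.

The waves are first obtained from the minimization problems
\begin{equation}\label{I}
I_\lambda=\inf\{E(\vp):\ \vp\in\dot H^1(\R^5),\ P(\vp)=\lambda\},\qquad\lambda>0,
\end{equation}
where
$$
E(\vp)=\int_{\R^5}|\nabla\vp|^2dx,\qquad P(\vp)=\int_{\R^5}F(y,\vp)\,dx,\qquad F(y,t)=2\int_0^{t_+}f(y,\sigma)\,d\sigma .
$$

\begin{teo}\label{main1}
Assume \eqref{H}. For every $\lambda>0$, problem \eqref{I} has a minimizer that is a monotone solitary wave, with a speed $c_\lambda\in(c_0,c_*)$. As $\lambda\to0$ we have $c_\lambda\to c_0$, $M\to0$ and $\|\bu-\bu_0\|_{L^2(\R^3)}\to0$. As $\lambda\to\infty$ we have $c_\lambda\to c_*$.
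\end{teo}

\begin{teo}\label{main2}
Assume \eqref{H}.
\begin{enumerate}
\item[(a)] A positive solitary wave of speed $c$ exists if and only if $c_0<c<c_*$. For $c\geq c_*$ there is no solitary wave of any sign.
\item[(b)] Every compact subinterval of $(c_0,c_*)$ is the set of speeds of a family of monotone solitary waves that is compact and connected for locally uniform convergence. Every $M\in(0,1]$ is the amplitude of a monotone solitary wave.
\item[(c)] For every $R>0$ there is $c_R<c_*$ such that the bubble of each monotone solitary wave with $c>c_R$ contains the ball $\{r^2+z^2\leq R^2\}$.
\end{enumerate}
\end{teo}

\begin{remark}
We add some comments on these statements.
\begin{enumerate}
\item[(1)] The interval of speeds is never empty, since $c_*\geq\sqrt2\,c_0$ by Lemma \ref{cross}(a). For the Rankine vortex of radius $a$ and angular velocity $\Omega$ it is
$2\Omega a/j_{0,1}<c<\sqrt2\,\Omega a$, where $j_{0,1}$ is the first zero of the Bessel function $J_0$.
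\item[(2)] For a monotone wave, $\partial_yY\geq1-\vp>0$ outside the bubble. There is thus no reversed flow, and each stream surface $Y=s>0$ is a graph over the whole axis.
\item[(3)] The waves have finite energy relative to $\bu_0$ and decay algebraically. They are smooth if $K$ is smooth and $M<1$. See Theorem \ref{decay}.
\item[(4)] The nonexistence statements concern \eqref{eq}. They do not cover flows with trapped eddies that have their own distributions of head and circulation.
\end{enumerate}
\end{remark}

The closest earlier results are the following. In a pipe, large solitary waves were computed numerically in \cite{LK}, and Wang and Rusak \cite{WR} gave a variational theory of breakdown states when the pipe has finite length. Vortex rings with swirl, which move in a fluid at rest at infinity, are constructed in \cite{Tu,Ab}. The spectral stability of columnar vortices is studied in \cite{GS}. The analogous problem for a stratified channel has a rigorous global theory \cite{BBT,Am,TEW,LF}, and \eqref{I} is a counterpart of the principle used in \cite{TEW,LF}. The threshold $c_*$ agrees with the pressure balance criteria for breakdown proposed in \cite{KEE,BCH}. To our knowledge, neither the existence of solitary waves on a vortex in $\R^3$ nor their range of speeds has been proved before.

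The proof of Theorem \ref{main1} adapts the scheme that Angulo and Saut \cite{AS} apply to two-layer systems with a deep layer. One minimizes a coercive quadratic form under a nonlinear constraint, excludes vanishing and dichotomy in the sense of Lions \cite{Li}, and reads the decay from the Green function of the linear part. In \cite{AS} the constraint is homogeneous, which gives sub-additivity and removes the multiplier. Here sub-additivity comes from stretching along the axis, and the multiplier is the speed. To reach {\it every} speed we add a fixed point argument. Its main ingredient is Lemma \ref{nofront}, which prevents a wave from broadening into a pair of fronts.

Section 2 solves the minimization problem. Section 3 treats decay, the bounds on the speed and the bubble. Section 4 gives existence at a prescribed speed, and Section 5 lists some open questions. Two appendices contain the passage to the Euler equations and the facts we use about the fixed point index.

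\vspace{0.3cm}
\noindent{\bf Notations.}
All functions on $\R^4$ or $\R^5$ are radial in $x'$, so that $dx'=4\pi^2y\,dy$. The gradient in $x'$ is $\nabla'$, and $|W|_1=\int_0^\infty|W(y)|\,dy$. For $\phi\in\dot H^1(\R^4)$ we set
$$
E_0(\phi)=\int_{\R^4}|\nabla\phi|^2dx',\qquad P_0(\phi)=\int_{\R^4}F(y,\phi)\,dx'.
$$
We write $\chi_k(x)=\chi(k|x|)$, where $\chi$ is smooth, $0\leq\chi\leq1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Finally,
$\mathcal L=\partial_r^2-r^{-1}\partial_r+\partial_z^2=2y\partial_y^2+\partial_z^2$, so that $\mathcal L(y\vp)=y\Delta\vp$.

\section{Existence of solitary wave solutions by minimization}

Truncating $\vp$ to $[0,1]$ preserves $P$ and does not increase $E$. We may therefore assume $0\leq\vp\leq1$ in \eqref{I}. The next Proposition collects the properties of $I_\lambda$ that we need.

\begin{prop}\label{propI}
\begin{enumerate}
\item[(a)] $\lambda\mapsto I_\lambda/\lambda$ is nonincreasing.
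\item[(b)] $I_\lambda\geq\mu_*\lambda$, and $I_\lambda/\lambda\to\mu_*$ as $\lambda\to\infty$. For each $\mu>\mu_*$ there is a compactly supported $\vp$ with $E(\vp)<\mu P(\vp)$.
\item[(c)] $I_\lambda<\mu_0\lambda$ for every $\lambda>0$.
\item[(d)] $I_\lambda$ has a minimizing sequence of monotone functions with values in $[0,1]$.
\end{enumerate}
\end{prop}

Its proof rests on a study of the cross-section.

\begin{lema}\label{cross}
\begin{enumerate}
\item[(a)] If $W\geq0$, then $\int_{\R^4}W(y)\phi^2dx'\leq\frac12|W|_1E_0(\phi)$.
\item[(b)] $\sup_{\phi\neq0}P_0(\phi)/E_0(\phi)=c_*^2$.
\item[(c)] The equation $-\Delta\phi_0=\mu_0\Phi\phi_0$ in $\R^4$ has a nonincreasing solution with $\phi_0(0)=1$ and $0<\phi_0\leq C(1+r)^{-2}$. In particular,
\begin{equation}\label{cut}
\int_{\R^5}\phi_0^2|\nabla\chi_k|^2dx\leq Ck\log(1/k),\qquad 0<k<\tfrac12 .
\end{equation}
\item[(d)] If $0<\delta<1$ and $0<\mu<(1-\delta)\mu_0$, then $-\Delta h=\mu\Phi((1-\delta)y)h$ in $\R^4$ has a solution with $0<\inf h\leq h\leq1$.
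\end{enumerate}
\end{lema}

\begin{proof}
The map $\phi\mapsto u=y\phi$ identifies the radial functions of $\dot H^1(\R^4)$ with $\{u:u(0)=0,\ u'\in L^2(0,\infty)\}$, and
\begin{equation}\label{u}
E_0(\phi)=8\pi^2\int_0^\infty u'^2dy,\qquad \frac{u(y)^2}{y}\leq\frac{E_0(\phi)}{8\pi^2},\qquad \Delta\phi=2u''.
\end{equation}
Since $\int W\phi^2dx'=4\pi^2\int Wu^2y^{-1}dy$, item (a) follows.

For (b), let $0\leq\phi\leq1$ and $Y=y-u$. The substitution $s=(1-\sigma)y$ in $F$ and Fubini's theorem give
\begin{equation}\label{P0}
P_0(\phi)=8\pi^2\int_0^\infty\Phi(s)\int_{\{y>s,\ Y(y)<s\}}\Big(1-\frac sy\Big)dy\,ds .
\end{equation}
Let $\xi=\sup\{y:Y(y)<s\}$. By \eqref{u}, $\xi$ is finite, and $u(\xi)=\xi-s$. The inner integral is at most $(\xi-s)^2/\xi=u(\xi)^2/\xi$, so $P_0\leq c_*^2E_0$. For $\phi=\min\{1,b/y\}$ we have $E_0=8\pi^2b$, and the inner integral is $b-s\log(1+b/s)$. Hence $P_0/E_0\to c_*^2$ as $b\to\infty$.

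For (c), the form $\int\Phi\phi^2$ is weakly sequentially continuous, by \eqref{u} and dominated convergence. So the supremum in \eqref{speeds} is attained at some $\phi_0\geq0$. It solves the equation, and is therefore $C^1$ and positive. The function $u_0=y\phi_0$ is positive and concave, with $u_0'\to0$. Thus $u_0$ is nondecreasing, $\phi_0$ is nonincreasing, and for every $y_1>0$
$$
u_0(y)=\frac{\mu_0}2\int_0^\infty\min\{y,s\}\Phi(s)\phi_0(s)\,ds
\leq\frac{\mu_0}2\int_0^{y_1}\Phi u_0\,ds+\frac{\mu_0}{2}u_0(y)\int_{y_1}^\infty\Phi\,ds .
$$
Taking $y_1$ large shows that $u_0$ is bounded.

For (d), let $h$ be the regular radial solution with $h(0)=1$. Put $u=yh$ and $u_\delta(y)=u_0((1-\delta)y)$. The Wronskian $u'u_\delta-uu_\delta'$ vanishes at $0$, and its derivative is
$$
\big((1-\delta)\mu_0-\mu\big)\Phi((1-\delta)y)\frac{uu_\delta}{2y}.
$$
Hence $u/u_\delta$ increases as long as $u>0$, so $u$ is positive and concave on $(0,\infty)$. Moreover $u'u_\delta$ has a positive lower bound on $[1,\infty)$. As $u_\delta$ is bounded, we obtain $0<\inf u'\leq h\leq1$.
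\end{proof}

We also note that a dilation in \eqref{speeds} gives
\begin{equation}\label{dil}
(1-\delta)\mu_0\int_{\R^5}\Phi((1-\delta)y)\vp^2dx\leq E(\vp),\qquad0\leq\delta<1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{propI}]
(a) Write $E=D+T$, with $D=\int|\nabla'\vp|^2$ and $T=\int\vp_z^2$. The function $\vp^t(x)=\vp(x',z/t)$ satisfies
\begin{equation}\label{stretch}
P(\vp^t)=tP(\vp),\qquad E(\vp^t)=tD(\vp)+t^{-1}T(\vp).
\end{equation}
So the constraint set is never empty, and $I_{t\lambda}\leq tI_\lambda$ for $t\geq1$.

(b) The lower bound is Lemma \ref{cross}(b), integrated in $z$. If $\mu>\mu_*$, there is $\phi\geq0$ with $E_0(\phi)<\mu P_0(\phi)$. Replacing $\phi$ by $(\phi-\epsilon)_+$, we may assume that it has compact support. For $\vp=\phi(x')\min\{1,(L+1-|z|)_+\}$ we have $E(\vp)=2LE_0(\phi)+O(1)$ and $P(\vp)\geq2LP_0(\phi)$. Thus $E<\mu P$ for large $L$, and the limit follows from (a).

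(c) For $0\leq t\leq1$ set
$$
N(y,t)=F(y,t)-\Phi(y)t^2=2\int_0^t\sigma\big[\Phi((1-\sigma)y)-\Phi(y)\big]d\sigma .
$$
It is nonnegative and nondecreasing in $t$. Let $\nu=-d\Phi$, and fix $y_1$ with $\nu((0,y_1/2))>0$. For $0<\sigma\leq\frac12$, Fubini's theorem gives
\begin{equation}\label{cubic}
\int_0^{y_1}\big[\Phi((1-\sigma)y)-\Phi(y)\big]y\,dy
\geq\int_{(0,y_1/2)}\int_s^{s/(1-\sigma)}y\,dy\,d\nu(s)
\geq\sigma\int_{(0,y_1/2)}s^2d\nu .
\end{equation}
Take $\vp=\epsilon\phi_0\chi_\epsilon$ with $\epsilon$ small. On $\{y<y_1,\ |z|<1/(2\epsilon)\}$ we have $\vp\geq\epsilon/C$, so \eqref{cubic} yields $\int N(y,\vp)\,dx\geq\epsilon^2/C$. By the equation for $\phi_0$ and \eqref{cut},
$$
E(\vp)-\mu_0\int\Phi\vp^2dx=\epsilon^2\int\phi_0^2|\nabla\chi_\epsilon|^2dx\leq C\epsilon^3\log(1/\epsilon).
$$
Hence $E(\vp)<\mu_0P(\vp)$, while $P(\vp)\leq c_*^2E(\vp)\leq C\epsilon$. This proves (c) for arbitrarily small $\lambda$, and (a) extends it to all $\lambda$.

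(d) Apply Schwarz symmetrization in $x'$ and then Steiner symmetrization in $z$. The result is monotone, and $E$ does not increase. Since
$$
P(\vp)=2\int_0^1\sigma\int_{\{\vp>\sigma\}}\Phi((1-\sigma)y)\,dx\,d\sigma
$$
and $\Phi$ is nonincreasing, $P$ does not decrease. Multiplication by a constant in $(0,1]$ restores the constraint.
\end{proof}

\begin{remark}\label{null}
If $\vp\leq1$ is monotone, then $Y$ is strictly increasing in $y$ where it is positive. The sets $\{Y=s\}$, $s>0$, are therefore null. In particular, $\Phi$ is continuous at $Y(x)$ for almost every $x$ with $\vp(x)<1$.
\end{remark}

Let $\vp_n$ be a minimizing sequence as in (d). Along a subsequence, it converges weakly in $\dot H^1$ and almost everywhere to a monotone function $\vp$.

\begin{lema}\label{Nconv}
$\int N(y,\vp_n)\,dx\to\int N(y,\vp)\,dx$.
\end{lema}

\begin{proof}
On bounded sets this follows from dominated convergence, so we only need uniformly small tails. Fix $\delta\in(0,\frac12)$ and let $S_n=\{\vp_n>\delta\}$.

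Outside $S_n$ we have $N\leq W_\delta\vp_n^2$, where $W_\delta(y)=\Phi((1-\delta)y)-\Phi(y)$ and $|W_\delta|_1\leq2c_*^2\delta$. By Lemma \ref{cross}(a), this part contributes at most $C\delta$.

On $S_n$ we use $N\leq F\leq\min\{\Phi(0),2c_*^2/y\}$. The Sobolev inequality gives $|S_n|\leq C_\delta$, so $S_n\cap\{y>L\}$ contributes at most $C_\delta/L$. By monotonicity, $y^2|z|\leq C_\delta$ on $S_n$. Lemma \ref{cross}(a) then gives
$$
|S_n\cap\{|z|>L\}|\leq\delta^{-2}\int_{\{y\leq C_\delta L^{-1/2}\}}\vp_n^2\,dx\leq C_\delta L^{-1/2}.
$$
We let $L\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
{\it Compactness.} Let $\theta=P(\vp)$. The form $\int\Phi\vp^2$ is bounded on $\dot H^1$, so Lemma \ref{Nconv} and weak convergence give
$$
\lambda-\theta=\lim\int\Phi(\vp_n-\vp)^2dx\geq0,\qquad I_\lambda=E(\vp)+\lim E(\vp_n-\vp).
$$
By Proposition \ref{propI}(a) and \eqref{dil} with $\delta=0$,
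$$
I_\lambda\geq\frac\theta\lambda I_\lambda+\mu_0(\lambda-\theta).
$$
Since $I_\lambda<\mu_0\lambda$, this excludes both vanishing ($\theta=0$) and dichotomy ($0<\theta<\lambda$). Hence $\vp$ is a minimizer.

{\it The equation.} Let $\zeta\in C_c^\infty(\R^5)$. By Remark \ref{null} and dominated convergence, the right derivative of $P(\vp+\epsilon\zeta)$ at $\epsilon=0$ is
$$
P'(\zeta)=2\int f(y,\vp)\zeta\,dx+2\Phi(0)\int_{\{\vp=1\}}\min\{\zeta,0\}\,dx .
$$
We restore the constraint by stretching $\vp+\epsilon\zeta$ with $t=\lambda/P(\vp+\epsilon\zeta)$. Minimality and \eqref{stretch} give
$$
2\int\nabla\vp\cdot\nabla\zeta\,dx\geq\mu P'(\zeta),\qquad
\mu:=\frac{D(\vp)-T(\vp)}{\lambda}\leq\frac{I_\lambda}\lambda<\mu_0 .
$$
Applying this to $\pm\zeta$, we find
$$
\Big|\int\big(\nabla\vp\cdot\nabla\zeta-\mu f(y,\vp)\zeta\big)dx\Big|\leq|\mu|\Phi(0)\int_{\{\vp=1\}}|\zeta|\,dx .
$$
Thus $\Delta\vp+\mu f(y,\vp)$ is a bounded function that vanishes outside $\{\vp=1\}$. It follows that $\vp\in W^{2,p}_{\rm loc}$. Then $\Delta\vp=0$ almost everywhere on $\{\vp=1\}$, and \eqref{eq} holds.

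Since $\vp$ and $\Delta\vp$ are bounded, $\vp$ is Lipschitz. It lies in $L^{10/3}$, so it tends to zero at infinity. It cannot be subharmonic, so $\mu>0$. Hence $\vp$ is a solitary wave, with $c_\lambda=\mu^{-1/2}>c_0$.

{\it The two limits.} Here we use Theorems \ref{decay} and \ref{speed}, whose proofs do not depend on the present one. The second gives $\mu_*<\mu\leq I_\lambda/\lambda$. So $c_\lambda<c_*$, and $c_\lambda\to c_*$ as $\lambda\to\infty$.

As $\lambda\to0$, we have $\vp\to0$ in $L^{10/3}$ with a uniform Lipschitz bound, so $M\to0$. Testing \eqref{eq} with $(\vp-\epsilon)_+$ and letting $\epsilon\to0$, we obtain from \eqref{dil}
$$
E(\vp)=\mu\int\Phi(Y)\vp^2dx\leq\frac{\mu}{(1-M)\mu_0}E(\vp).
$$
Thus $\mu\to\mu_0$. The convergence of $\bu$ follows from \eqref{L2} below.
\end{proof}

\section{Regularity, decay and speed of the solitary waves}

\subsection{Regularity and decay}

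As for internal waves over a deep layer, the outer flow prevents exponential decay.

\begin{teo}\label{decay}
Let $\vp$ be a solitary wave with $c>c_0$. Then $\vp>0$ and
$$
C^{-1}(1+|x|)^{-3}\leq\vp\leq C(1+|x|)^{-3},\qquad|\nabla\vp|\leq C(1+|x|)^{-3}.
$$
Moreover $\bu-\bu_0\in L^2(\R^3)$. If $M<1$, then
\begin{equation}\label{L2}
\|\bu-\bu_0\|^2_{L^2(\R^3)}\leq\frac{c^2}{2\pi}E(\vp),
\end{equation}
and $\bu$ is smooth provided $K\in C^\infty([0,\infty))$.
\end{teo}

\begin{proof}
Choose $\delta$ and $h$ as in Lemma \ref{cross}(d), and put $w=\vp/h$. Where $\vp<\delta$,
$$
\dv(h^2\nabla w)=\mu h\vp\big[\Phi((1-\delta)y)-\Phi((1-\vp)y)\big],
$$
and the bracket is nonnegative. Thus $w$ is a supersolution where it is negative. It tends to zero at infinity, so $\vp\geq0$. Then $\vp$ is superharmonic, which gives positivity and the lower bound.

Outside a ball, $w$ is a subsolution. The operator $\dv(h^2\nabla\,\cdot\,)$ is uniformly elliptic with bounded coefficients, so its fundamental solution in $\R^5$ is comparable to $|x|^{-3}$ \cite{LSW}. The maximum principle gives the upper bound, and interior estimates give the bound on $\nabla\vp$.

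By \eqref{u}, the meridional part of $\bu$ has squared norm $c^2E(\vp)/4\pi$. From $K(s)^2\geq s^2\Phi(s)$ we get $0\leq K'\leq\sqrt\Phi$, and so $|K(y)-K(Y)|\leq y\vp\sqrt{\Phi(Y)}$. The azimuthal part of $\bu-\bu_0$ therefore has squared norm at most $\frac1{4\pi}\int_{\R^5}\Phi(Y)\vp^2dx$. This is finite, and it equals $c^2E(\vp)/4\pi$ when $M<1$.

If $K$ is smooth, so are $K(s)/s$ and $\Phi(s)=K(s)K'(s)/s$. When $M<1$, a bootstrap in \eqref{eq} shows that $\vp$, and hence $\bu$, is smooth.
\end{proof}

\subsection{Bounds on the speed}

For a positive solitary wave we define
$$
g(s)=\sup\{\vp(x):Y(x)\geq s\},\qquad s\geq0 .
$$
This function is nonincreasing, and $g\leq M$. Also $g(s)<1$ for $s>0$, since $\vp<1$ on the compact set $\{Y\geq s,\ \vp\geq\frac12\}$.

\begin{teo}\label{speed}
Every positive solitary wave satisfies $c_0<c<c_*$ and
\begin{equation}\label{amp}
c^2M(2-M)\leq\int_0^\infty\Phi(s)g(s)\,ds .
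\end{equation}
\end{teo}

\begin{proof}
Suppose that $c\leq c_0$. Outside a closed ball $B$ containing the bubble we have $-\Delta\vp\geq\mu_0\Phi\vp$. Let $0<m<\min_B\vp/\phi_0$. Then $w=\min\{\vp/\phi_0,m\}$ is positive and satisfies $\dv(\phi_0^2\nabla w)\leq0$ in all of $\R^5$. Testing with $\chi_k^2/w$ gives
$$
\int\phi_0^2\chi_k^2|\nabla\log w|^2dx\leq4\int\phi_0^2|\nabla\chi_k|^2dx .
$$
By \eqref{cut}, $w$ is constant, so $\vp\geq m\phi_0$. This contradicts the decay of $\vp$ along the axis.

Suppose next that \eqref{amp} fails, that is, $(1-M)^2+\mu\int\Phi g<1$. The function $\mu\Phi g$ is bounded, nonincreasing and integrable. It thus has continuous majorants whose integrals are arbitrarily close to its own. We can therefore find $G\in C^1([0,\infty))$ and $\epsilon>0$ with
$$
G(0)>(1-M)^2,\qquad G(\infty)<1,\qquad G'(s)\geq\mu\Phi(s)g(s)+\epsilon e^{-s}.
$$
Set $Z=\int_0^YG(s)^{-1/2}ds-y$. Then
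$$
y\Big(\frac{1-\vp}{\sqrt{G(\infty)}}-1\Big)\leq Z\leq y\Big(\frac{1-\vp}{\sqrt{G(0)}}-1\Big).
$$
So $Z$ vanishes on the axis and is nonnegative outside a compact set. It is negative at points off the axis that are close to a maximum point of $\vp$. Hence $Z$ has a negative minimum at some $x_0$ off the axis.

At $x_0$ we have $\nabla Y=\sqrt{G(Y)}\,\nabla y$, so $|\nabla Y|^2=2yG(Y)$. Since $\mathcal Ly=0$ and $\mathcal LY=\mu yf(y,\vp)\leq\mu y\Phi(Y)g(Y)$,
$$
\sqrt{G(Y)}\,\mathcal LZ=\mathcal LY-\frac{G'(Y)}{2G(Y)}|\nabla Y|^2
\leq y\Big[G'(Y)\Big(1-\frac{|\nabla Y|^2}{2yG(Y)}\Big)-\epsilon e^{-Y}\Big].
$$
The right side is continuous, and negative at $x_0$. This contradicts the maximum principle and proves \eqref{amp}.

If $M<1$, then \eqref{amp} gives $c^2<c^2(2-M)\leq c_*^2$. If $M=1$, it gives $c^2\leq\int\Phi g<c_*^2$.
\end{proof}

Theorems \ref{decay} and \ref{speed} prove the nonexistence statements in Theorem \ref{main2}(a).

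\subsection{Formation of a bubble}

\begin{lema}\label{bubble}
Let $\vp_n$ be monotone functions that are of class $W^{2,p}_{\rm loc}$, for all $p<\infty$, and satisfy $-\Delta\vp_n\geq\mu_*f(y,\vp_n)$ in $\{|x|<n\}$. Assume that $\liminf\vp_n(r,0)\geq1$ for every $r$. Then, for every $R$, we have $\vp_n\geq1$ on $\{|x|\leq R\}$ when $n$ is large.
\end{lema}

\begin{proof}
The $\vp_n$ are nonnegative and superharmonic. In the half-ball $\{|x|<\rho,\ z>0\}$ they are bounded below by $1-o(1)$ times the harmonic measure of the flat face. Letting $\rho\to\infty$, we see that $(1-\vp_n)_+\to0$ locally uniformly in $\R^5$.

We conclude with the nondegeneracy argument for the obstacle problem \cite{Ca}. For large $n$,
$$
\Delta(1-\vp_n)\geq\kappa:=\mu_*\Phi(0)/2\qquad\text{on }\{\vp_n<1,\ |x|<R+1\}.
$$
Suppose that $\vp_n(x_0)<1$ with $|x_0|\leq R$. The function $1-\vp_n-\frac\kappa{10}|x-x_0|^2$ is subharmonic in $\{\vp_n<1,\ |x-x_0|<1\}$. It is positive at $x_0$, and nonpositive where $\vp_n=1$. So it is positive at some point with $|x-x_0|=1$. There $1-\vp_n>\kappa/10$, which is impossible for large $n$.
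\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(c)]
Let $\vp_n$ be monotone solitary waves with $c_n\to c_*$. By \eqref{amp}, $M_n\geq2-c_*^2/c_n^2\to1$, and then $\int\Phi(1-g_n)\,ds\to0$. Fix $s>0$ with $\Phi(2s)>0$. Since $g_n$ is nonincreasing, $g_n(s)\to1$.

There are thus points $(r_n,z_n)$ at which $\vp_n\to1$ and $(1-\vp_n)r_n^2/2\geq s$. In particular $r_n\to\infty$. By monotonicity, $\vp_n(r,0)\to1$ for every $r$, and Lemma \ref{bubble} applies.
\end{proof}

\section{Existence of solitary wave solutions at a prescribed speed}

The speeds $c_\lambda$ might skip some values. To reach all of them we solve a regularized problem in large cylinders and pass to the limit, as is done for stratified fluids in \cite{Am}. The danger is that the limit tends, as $|z|\to\infty$, to a second columnar flow. The following Lemma will exclude this.

\begin{lema}\label{nofront}
Let $\mu>0$, and let $\phi\not\equiv0$ be a nonincreasing solution of $-\Delta\phi=\mu f(y,\phi)$ in $\R^4$, with $0\leq\phi\leq\min\{1,C/y\}$. Then $\mu P_0(\phi)<E_0(\phi)$.
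\end{lema}

\begin{proof}
The function $u=y\phi$ is bounded and concave. So $q=u'$ is continuous and nonincreasing, with $q(0)=\phi(0)\in(0,1]$ and $q(\infty)=0$. Let $b=\inf\{y:\phi(y)<1\}$. If $b>0$, then $q=1$ on $[0,b]$. The function $Y=y-u$ maps $(b,\infty)$ increasingly onto $(0,\infty)$, and there $\mu\Phi(Y)\phi=-2q'$.

Introduce the convex function
$$
k(t)=1+\frac{(1-t)\log(1-t)}t=\sum_{j\geq1}\frac{t^j}{j(j+1)},\qquad0\leq t\leq1 .
$$
For $s=Y(y)$, the inner integral in \eqref{P0} is $y-s-s\log(y/s)=y\phi\,k(\phi)$. Changing variables and integrating by parts, we obtain
\begin{align*}
\frac{\mu P_0(\phi)}{8\pi^2}&=\int_b^\infty\mu\Phi(Y)\,y\phi\,k(\phi)(1-q)\,dy
=-\int_b^\infty\big(q(2-q)\big)'\,yk(\phi)\,dy\\
&=b+\int_b^\infty q(2-q)\big(yk(\phi)\big)'dy .
\end{align*}
For the boundary terms we used $k(1)=1$ and $yk(\phi)\leq u\leq C$. Since $y\phi'=q-\phi$, convexity gives
$$
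\big(yk(\phi)\big)'=k(\phi)+k'(\phi)(q-\phi)\leq k(q).
$$
Finally, for $0<q<1$,
$$
q-(2-q)k(q)=\frac{(1-q)(2-q)}q\Big(\log\frac1{1-q}-\frac{2q}{2-q}\Big)>0,
$$
and the left side vanishes at $q=0$ and $q=1$. As $q$ takes values in $(0,1)$ on some interval,
$$
\frac{\mu P_0(\phi)}{8\pi^2}<b+\int_b^\infty q^2dy=\frac{E_0(\phi)}{8\pi^2}.\qedhere
$$
\end{proof}

We now define the approximate problems. Extend $\Phi$ by $\Phi(0)$ to $s<0$, and set
$$
\Phi_n(s)=n\int_{s-1/n}^s\Phi(\sigma)\,d\sigma,\qquad
f_n(y,t)=t\,\Phi_n((1-t)y)\min\{1,(n+1-nt)_+\}\quad(t\geq0).
$$
Each $\Phi_n$ is Lipschitz and satisfies \eqref{H}. Moreover $\Phi\leq\Phi_{n+1}\leq\Phi_n$ and $|\Phi_n-\Phi|_1\to0$. The function $f_n$ is nonincreasing in $y$, and $f\leq f_n\leq2\Phi(0)$. Let $F_n(y,t)=2\int_0^tf_n(y,\sigma)\,d\sigma$.

In the cylinder $\Omega_n=\{r<n,\ |z|<n\}$ we consider
\begin{equation}\label{eqn}
-\Delta\vp=\mu f_n(y,\vp)\ \text{ in }\Omega_n,\qquad\vp=0\ \text{ on }\partial\Omega_n,
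\end{equation}
and we extend solutions by zero. Nonnegative solutions satisfy $\vp\leq1+1/n$, by the maximum principle. They belong to $W^{2,p}(\Omega_n)$, by odd reflection across $z=\pm n$.

\begin{prop}\label{limit}
Let $\vp_n$ be monotone solutions of \eqref{eqn}, along a sequence $n\to\infty$, with parameters $\mu_n\to\mu>\mu_*$. Suppose that $\min_{\overline B}\vp_n<1$ for a fixed ball $B$. Then a subsequence converges in $C^1_{\rm loc}$, either to zero or to a monotone solitary wave of speed $\mu^{-1/2}$.
\end{prop}

\begin{proof}
By interior estimates, a subsequence converges in $C^1_{\rm loc}$ and weakly in $W^{2,p}_{\rm loc}$ to a monotone $\vp\leq1$. By Remark \ref{null}, $f_n(y,\vp_n)\to f(y,\vp)$ almost everywhere on $\{\vp<1\}$. On $\{\vp=1\}$ we have $\Delta\vp=0$ almost everywhere. So $\vp$ solves \eqref{eq}, and it remains to show that it tends to zero at infinity.

{\it Decay in $r$.} By Lemma \ref{bubble}, there are $r_1,\delta>0$ with $\vp_n(r_1,0)\leq1-\delta$ along a subsequence. By monotonicity,
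$$
-\Delta\vp_n\leq W(y)\vp_n\quad\text{in }\Omega_n\cap\{r>r_1\},\qquad W(y)=\Phi_1(\delta y)\sup_n\mu_n .
$$
Choose $y_1>r_1^2/2$ with $\int_{y_1}^\infty W\leq1$, and set
$$
\overline u(y)=1+\int_{y_1}^\infty\min\{y,s\}\frac{W(s)}s\,ds\in[1,2].
$$
For $y>y_1$ we have $-2y\overline u''=2W\geq W\overline u$. Thus $\overline u/y$ is a positive supersolution of $-\Delta-W$. The maximum principle in $\Omega_n\cap\{y>y_1\}$ gives
\begin{equation}\label{rdecay}
\vp_n\leq2y_1/y\qquad\text{for }y\geq y_1 .
\end{equation}

Since $W$ is nonincreasing and integrable, $W\leq Cr^{-2}$. For large $\rho$ and any $a\in\R$, Caccioppoli's inequality and \eqref{rdecay} bound the integral of $|\nabla\vp_n|^2$ over $\{\rho<r<2\rho,\ |z-a|<\rho\}$ by $C\rho^{-2}\rho^{-4}\rho^5=C/\rho$. Also $F_n(y,\vp_n)\leq CW\vp_n^2\leq Cr^{-6}$ for large $r$. Summing over dyadic shells, we get
\begin{equation}\label{tail}
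\int_a^{a+1}\!\!\int_{r>\rho}\big(|\nabla\vp_n|^2+F_n(y,\vp_n)\big)dx'dz\leq\frac C\rho,
\end{equation}
uniformly in $n$ and $a$. The bounds \eqref{rdecay} and \eqref{tail} pass to $\vp$, with $F$ in place of $F_n$.

{\it Decay in $z$.} Multiplying \eqref{eqn} by $\partial_z\vp_n$ shows that the flow force
$$
\int_{r<n}\big(|\nabla'\vp_n|^2-(\partial_z\vp_n)^2-\mu_nF_n(y,\vp_n)\big)dx'
$$
is constant for $|z|\leq n$. It is nonpositive at $z=n$. We integrate over $(a,a+1)$ and let $n\to\infty$, using \eqref{tail}:
$$
\int_a^{a+1}\!\!\int_{\R^4}\big(|\nabla'\vp|^2-\vp_z^2-\mu F(y,\vp)\big)dx'dz\leq0 .
$$
As $a\to\infty$, the translates $\vp(x',z+a)$ converge in $C^1_{\rm loc}$ to a nonincreasing function $\phi(x')$. As before, $\phi$ solves \eqref{eq}, and it satisfies \eqref{rdecay}. Using \eqref{tail} again, we obtain $E_0(\phi)\leq\mu P_0(\phi)$. Lemma \ref{nofront} forces $\phi=0$.

Hence $\vp(r,z)\leq\vp(0,z)\to0$ as $|z|\to\infty$. Together with \eqref{rdecay}, this completes the proof.
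\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(a) and (b)]
Fix $J=[\mu_1,\mu_2]\subset(\mu_*,\mu_0)$. We follow the pattern of Amann's three solutions theorem \cite{A}.

{\it Step 1: two barriers.} By Lemma \ref{cross}(a), the linear speed \eqref{speeds} associated with $\Phi_m$ tends to $c_0$ as $m\to\infty$. For $m$ large and $\delta$ small we can thus apply Lemma \ref{cross}(d) to $\Phi_m$ and $\mu_2$, and we also have $\mu_2<(1-\delta)\mu_0$. The function $\overline\vp=\delta h$ satisfies
$$
0<\inf\overline\vp\leq\overline\vp\leq\delta,\qquad-\Delta\overline\vp\geq\mu f_n(y,\overline\vp)\qquad(n\geq m,\ \mu\in J).
$$

By Proposition \ref{propI}(b), $E-\mu_1P$ takes a negative value on $H^1_0(B)$ for some ball $B$ centered at the origin. For small $\epsilon$, this remains true when $f$ is replaced by
$$
\underline f(y,t)=t_+\,\vartheta(t)\,\frac1\epsilon\int_0^\epsilon\Phi((1-t)y+\sigma)\,d\sigma .
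$$
Here $\vartheta$ is a continuous cutoff with values in $[0,1]$, equal to $1$ for $t\leq1-2\epsilon$ and to $0$ for $t\geq1-\epsilon$. The function $\underline f$ is bounded and continuous, and $\underline f\leq f$ for $t\geq0$. The modified functional therefore has a minimizer $\underline\vp\in H^1_0(B)$. It is continuous, and
$$
0\leq\underline\vp\leq1-\epsilon,\qquad E(\underline\vp)<\mu_1P(\underline\vp),\qquad
-\Delta\underline\vp\leq\mu f_n(y,\underline\vp)\ \text{ in }B\quad(\mu\geq\mu_1).
$$
The second inequality and \eqref{dil} show that $\max\underline\vp>\delta$. Note that $B$ and $\underline\vp$ do not depend on $\mu_2$.

{\it Step 2: the approximate problems.} Let $n\geq m$ be such that $\overline B\subset\Omega_n$. Let $\mathcal K$ be the closed convex set of monotone functions in $C(\overline\Omega_n)$ that vanish on $\partial\Omega_n$ and are at most $2$. Choose $\Lambda>0$ so that $t\mapsto\mu f_n(y,t)+\Lambda t$ is strictly increasing on $[0,2]$ for $r\leq n$ and $\mu\in J$. With Dirichlet conditions, define
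$$
\mathcal T_\mu\vp=(\Lambda-\Delta)^{-1}\big(\mu f_n(y,\vp)+\Lambda\vp\big).
$$
This map is continuous and compact on $J\times\mathcal K$.

For $\vp\in\mathcal K$, the function in parentheses is monotone and lies in $[0,2\Lambda]$. Hence $0\leq\mathcal T_\mu\vp\leq2$. Comparing $\mathcal T_\mu\vp$ with its reflections in the hyperplanes $\{z=a\}$ and $\{x_1=a\}$, $a>0$, the maximum principle shows that it is monotone. Thus $\mathcal T_\mu(\mathcal K)\subset\mathcal K$.

The sets
$$
U_1=\{\vp\in\mathcal K:\vp<\overline\vp\text{ on }\overline\Omega_n\},\qquad
U_2=\{\vp\in\mathcal K:\vp>\underline\vp\text{ on }\overline B\}
$$
are nonempty, convex and relatively open. Their closures are disjoint, because $\max\underline\vp>\delta$. The strong maximum principle gives $\mathcal T_\mu(\overline U_i)\subset U_i$. Here we use that $\overline\vp>0$ on $\partial\Omega_n$, and that $\mathcal T_\mu\vp>0$ on $\partial B$ when $\vp\neq0$.

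Theorem \ref{index} now provides a compact connected set $\mathcal C_n$ of solutions $(\mu,\vp)$ of \eqref{eqn}. It projects onto $J$, and its elements satisfy $\vp\notin U_1\cup U_2$. Consequently
\begin{equation}\label{pinned}
\vp(0)\geq\inf\overline\vp>0,\qquad\min_{\overline B}\vp\leq1-\epsilon .
\end{equation}

{\it Step 3: the limit.} By interior estimates, the union of the $\mathcal C_n$ is relatively compact in the metrizable space $J\times C_{\rm loc}(\R^5)$. A subsequence of $\mathcal C_n$ therefore converges in the Hausdorff distance to a compact connected set $\mathcal C_J$, which projects onto $J$. By \eqref{pinned} and Proposition \ref{limit}, each element of $\mathcal C_J$ is a monotone solitary wave. This proves the existence part of (a) and the first assertion of (b).

{\it Step 4: the amplitudes.} By part (c), we can fix $\mu_1$ so close to $\mu_*$ that every monotone wave with $\mu=\mu_1$ has $M=1$. We claim that the amplitudes of the waves of $\mathcal C_J$ with $\mu=\mu_2$ tend to zero as $\mu_2\uparrow\mu_0$.

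Otherwise, a diagonal choice gives monotone solutions $\vp_n$ of \eqref{eqn} whose parameters tend to $\mu_0$, with $\inf_n\vp_n(0)>0$ and $\min_{\overline B}\vp_n<1$. Proposition \ref{limit} then yields a positive solitary wave of speed $c_0$. This contradicts Theorem \ref{speed} and proves the claim.

Since $M=\vp(0)$ is continuous on the connected set $\mathcal C_J$, every amplitude in $(0,1]$ occurs.
\end{proof}

\section{Conclusion and open problems}

For every vortex satisfying \eqref{H}, we have found the exact range of speeds of the positive solitary waves. The waves extend from small bulges of the core to flows with a large stagnant bubble. The following questions are not settled here.
\begin{itemize}
\item Uniqueness at a given speed, and convergence of the rescaled small waves to the profiles of the long wave theory.
\item Sign-changing waves with $c\leq c_0$.
\item Vortices with an axial jet, or with a nonmonotone discriminant.
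\item The shape of the bubble as $c\to c_*$, and the stability of the waves.
\end{itemize}

\section{Appendix A}

We check that a solitary wave gives a solution of \eqref{euler}. In the moving frame, with $\psi=-cY$, the velocity is
$$
U=\bu-ce_z=\frac1r\big(-\psi_z\,e_r+K(Y)\,e_\theta+\psi_r\,e_z\big).
$$
It is divergence free. Since $K$ is Lipschitz with $K(0)=0$, and $\vp\in W^{2,p}_{\rm loc}(\R^5)$, formula \eqref{ansatz} shows that $U\in W^{1,p}_{\rm loc}(\R^3)$ for all $p<\infty$. Its curl is
$$
\operatorname{curl}U=\frac1r\big(-\partial_zK(Y)\,e_r-\mathcal L\psi\,e_\theta+\partial_rK(Y)\,e_z\big).
$$
Where $Y>0$, equation \eqref{eq} reads $c^2\mathcal LY=(y-Y)\Phi(Y)$. Since $K(s)K'(s)=s\Phi(s)$,
$$
U\times\operatorname{curl}U=\frac1{r^2}\big(c^2\mathcal LY+Y\Phi(Y)\big)\nabla Y=\frac12\Phi(Y)\nabla Y .
$$
On the bubble, $U$ and $\nabla Y$ vanish, so the identity holds there too. Hence $(U\cdot\nabla)U+\nabla\Pi=0$ almost everywhere and in the sense of distributions, with the continuous pressure
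$$
\Pi=\frac12\int_0^Y\Phi(s)\,ds-\frac12|U|^2 .
$$
Thus $\Pi=0$ in the bubble, while for the waves of Theorem \ref{decay} we have $\Pi\to\frac12(c_*^2-c^2)$ as $r\to\infty$. The condition $c<c_*$ says that the pressure in the bubble is below the ambient pressure.

\section{Appendix B}

We recall the form of the fixed point theorem used in Section 4. See \cite{A} for the fixed point index on closed convex sets.

\begin{teo}\label{index}
Let $\mathcal K$ be a bounded closed convex subset of a Banach space and $J$ a compact interval. Let $\mathcal T:J\times\mathcal K\to\mathcal K$ be continuous, with relatively compact range. Let $U_1,U_2\subset\mathcal K$ be nonempty, convex and relatively open, with disjoint closures, and assume that $\mathcal T_\mu(\overline U_i)\subset U_i$ for all $\mu\in J$. Then
$$
\{(\mu,\vp)\in J\times\mathcal K:\ \mathcal T_\mu\vp=\vp,\ \vp\notin\overline U_1\cup\overline U_2\}
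$$
contains a compact connected set that projects onto $J$.
\end{teo}

\begin{proof}
There are no fixed points on the relative boundaries of $U_1$ and $U_2$. A linear homotopy to a constant shows that $\mathcal T_\mu$ has index $1$ on each of $U_1$, $U_2$ and $\mathcal K$. By additivity, its index on $\mathcal K\setminus(\overline U_1\cup\overline U_2)$ is $-1$. The Leray--Schauder continuation principle gives the conclusion.
\end{proof}

\end{document}
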